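\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Obvious Strategyproofness with Money:\\ A Characterization and the Limits of Efficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which mechanisms with money are obviously strategyproof (OSP), and how much welfare can they attain? We characterize the OSP mechanisms on every convex domain of quasilinear preferences, in any finite dimension, as \emph{clock-and-lock auctions}. In such an auction personal bundle prices only rise, some of them are locked, and a bidder gives up a bundle only when she likes some locked bundle at least as much.

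We then determine the cost of obviousness in two central settings. In combinatorial auctions with $n$ bidders, $m$ goods and monotone valuations, no randomized OSP mechanism approximates welfare within a factor better than $(1-o(1))\min\{n,m^{1/2-o(1)}\}$. This holds even with unlimited communication, arbitrary subsidies and a known independent prior, and it matches the known upper bound up to a factor $m^{o(1)}$. In multi-unit auctions with decreasing marginal values, the best ratio of a deterministic, individually rational OSP mechanism without subsidies is $\Theta(\log\mu/\log\log\mu)$, where $\mu=\min\{n,m\}$. The previous bounds were $\sqrt2$ and $O(\log n)$.
\end{abstract}

\section{Introduction}

When preferences are quasilinear, the Vickrey--Clarke--Groves (VCG) mechanism reconciles efficiency with dominant strategies. Bidders, however, often fail to notice that truthful bidding is dominant. \citet{Li} calls a mechanism \textbf{obviously strategyproof} (OSP) if, whenever a bidder moves, the worst outcome of truthful play is at least as good for her as the best outcome of a deviation. The English auction of one good is both OSP and efficient. \citet{BG} show that efficiency becomes unattainable as soon as a second good is for sale, provided that losers pay nothing.

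This impossibility raises two questions. First, which mechanisms with money \emph{are} OSP? Structural answers are known for rich preferences without money \citep{PT}, and for money when private information is a single number \citep{Li,FPV,FV}. Neither case covers a bidder with separate values for two goods. Second, how much welfare is lost? \citet{Ron} shows that deterministic OSP mechanisms do very badly on several multidimensional domains. Two ways out have remained. One is randomization, which restores a constant share of the optimum on several of those domains \citep{RS}. The other is to sell identical units to bidders with decreasing marginal values, a setting to which Ron's impossibilities do not apply.

We answer the first question for all convex domains. These include the additive, submodular, subadditive and monotone valuations, decreasing marginal values, and unrestricted valuations over public alternatives. On each of them, a mechanism is OSP if and only if it is a \textbf{clock-and-lock auction}. Such an auction quotes every bidder a personal price for every bundle. Prices never fall, and the auctioneer may lock a price, promising that it will not rise either. A bidder forgoes a bundle only when, at current prices, a locked bundle is at least as good for her. The English auction is therefore the template for every OSP mechanism on these domains.

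For combinatorial auctions with $m$ goods, we find that randomization does not rescue efficiency. On monotone valuations and with enough bidders, every randomized OSP mechanism loses a factor $m^{1/2-o(1)}$. \citet{DNS} achieve $O(\sqrt m)$ with little more than a random sample and one posted price. Up to lower-order factors, no OSP mechanism improves on theirs, however long it runs, whatever it pays the bidders, and even if it knows the distribution of their values.

For identical units and decreasing marginal values, we settle the question, left open by \citet{Ron} and \citet{RS}, of whether a deterministic OSP mechanism can guarantee a constant share of the optimum. It cannot. With $n$ bidders and at least as many units, the optimal ratio is $\Theta(\log n/\log\log n)$, and a simple ascending auction of blocks of units attains it.

Section~\ref{sec:model} sets up the model, and Section~\ref{sec:char} presents the characterization. Sections~\ref{sec:ca} and~\ref{sec:mu} treat combinatorial and multi-unit auctions, and Section~\ref{sec:concl} concludes. The longer proofs are in the appendix.

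\section{Model and Definitions}\label{sec:model}

\subsection{The Design Problem}

Each bidder $i\in\{1,\dots,n\}$ has a finite set $A_i$ of \textbf{bundles} and a private \textbf{valuation} $v_i:A_i\to\mathbb R$ from a \textbf{domain} $V_i$. The feasible allocations form an arbitrary subset of $\prod_iA_i$. An \textbf{outcome} for $i$ is a pair $(a,p)$ of a bundle and a real payment, and it gives her utility $v_i(a)-p$.

In a \textbf{combinatorial auction}, bundles are sets of goods, allocated bundles are disjoint, and valuations are monotone with $v_i(\emptyset)=0$. In a \textbf{multi-unit auction}, bundles are quantities in $\{0,\dots,m\}$, and allocated quantities sum to at most $m$. A valuation has \textbf{decreasing marginal values} if $v_i(0)=0$ and $v_i(q)-v_i(q-1)$ is nonnegative and nonincreasing in $q$.

Section~\ref{sec:char} concerns convex sets of real valuations. In Sections~\ref{sec:ca} and~\ref{sec:mu} valuations are integer-valued, as in \citet{BG}, so that a discrete clock can run an exact English auction. Lower bounds for integer valuations carry over to every larger domain.

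\subsection{Mechanisms}

By Theorem~3.1 of \citet{BG}, every OSP-implementable social choice function is implemented by truthful play in an OSP game of the following form, which we call a \textbf{mechanism}. The game has perfect information, and its histories may be finite or infinite. Each history $h$ carries the set $V(h)=\prod_iV_i(h)$ of profiles that reach it. At a nonterminal history one bidder $i$ moves, and her actions partition $V_i(h)$ into nonempty sets. Each terminal history specifies a feasible allocation and payments. We disregard infinite histories that no profile reaches.

When the bidder $i$ is understood, $s$ denotes a profile of the others' valuations, and $u(v,s)$ is her utility when her valuation is $v$ and everyone is truthful. The set of outcomes that her valuations obtain against $s$ is her \textbf{menu} at $s$.

\subsection{Normative Criteria}

A mechanism is \textbf{OSP} if, whenever $i$ moves at $h$ and $v,v'\in V_i(h)$ choose different actions,
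\begin{equation}\label{eq:osp}
u(v,s)\ \ge\ v(a')-p'
\end{equation}
for all $s,s'\in V_{-i}(h)$, where $(a',p')$ is the outcome of $v'$ against $s'$. An OSP mechanism is strategyproof. Hence each menu lists at most one price per bundle, so it is finite, and each valuation obtains a favorite outcome on it.

The sets $V_{-i}(h)$ shrink along every path, so \eqref{eq:osp} also holds at $h$ for two valuations that parted ways at a subhistory of $h$. In particular, it holds in both directions when $v\in V_i(h)$ and $v'\notin V_i(h)$. We often use this as follows. Given an action of $i$ at $h$, let $T\subseteq V_i(h)$ be the set of valuations that choose it, and let $T'=V_i\setminus T$. We call $T$ and $T'$ the two \textbf{sides} of the action. An \textbf{outcome of a side} is one that some valuation on that side obtains against some $s\in V_{-i}(h)$. Then, against every $s\in V_{-i}(h)$, every valuation weakly prefers its own outcome to all outcomes of the opposite side.

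A \textbf{randomized OSP mechanism} is a lottery over OSP mechanisms. The \textbf{welfare} of an allocation is the sum of the bidders' values, and $\OPT$ is its maximum. A mechanism has \textbf{ratio} $\alpha$ if its expected welfare is at least $\OPT/\alpha$ on every profile. It is \textbf{individually rational} if truthful utilities are nonnegative, and it has \textbf{no subsidies} if payments are nonnegative. These two conditions are assumed only in Section~\ref{sec:mu}.

\section{Clock-and-Lock Auctions}\label{sec:char}

Suppose that at each history $h$, each bidder faces personal prices $\pi_h(a)\in[-\infty,\infty]$, and that some of her bundles with finite prices are marked as \textbf{locked}. A valuation $v$ \textbf{demands} the bundles that maximize $v(a)-\pi_h(a)$. It \textbf{covets} $a$ if
\[
v(a)-\pi_h(a)>v(c)-\pi_h(c)\qquad\text{for every locked bundle }c.
\]
A locked bundle is never coveted. If nothing is locked, then everything is coveted.

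\begin{definition}
A mechanism is a \textbf{clock-and-lock auction} if prices and locks can be assigned to its histories so that the following rules hold.
\begin{enumerate}
\item Along every path, prices never fall, and a locked bundle stays locked at the same price.
\item At a terminal history, each bidder receives a bundle that she demands and pays its price.
\item When a bidder moves, each of her unlocked bundles is \textbf{filed} under one of her actions. She can win that bundle only if she chooses that action, and she does choose it whenever she covets the bundle.
\end{enumerate}
\end{definition}

Every such auction is OSP. Indeed, suppose that a bidder with valuation $v$ deviates at $h$ and goes on to win $a$. She pays at least $\pi_h(a)$. At $h$, the bundle $a$ is either locked or filed under an action other than her truthful one, so she does not covet it. Some locked bundle $c$ therefore satisfies $v(c)-\pi_h(c)\ge v(a)-\pi_h(a)$. By Rules 1 and 2, truthful play gives her at least $v(c)-\pi_h(c)$.

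The converse is less apparent. The definition of OSP allows a mechanism to protect a bidder with different bundles in different contingencies. On a convex domain, a single bundle at a single price always suffices.

\begin{theorem}\label{thm:char}
If every $V_i\subseteq\mathbb R^{A_i}$ is convex, then a mechanism is OSP if and only if it is a clock-and-lock auction.
\end{theorem}

The remaining direction is proved in Appendix~\ref{app:char}. No assumption is made on feasibility, payments, tie-breaking or the size of the game.

The theorem identifies the questions that an OSP mechanism may ask. A valuation that covets $a$ at $h$ also coveted it at all earlier histories, so all such valuations have played alike so far. Call two bundles \emph{linked} if some valuation covets both. By Rule 3, the most that a bidder can disclose is which connected class of bundles she covets. She can say more only if she covets nothing, and then she is certain to receive a favorite bundle at current prices.

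With two bundles, one is locked while the price of the other rises, as in the personal-clock auctions of \citet{Li}. Consider next an additive bidder who faces a fixed price for good $x$ and a rising price for good $y$, so that $\emptyset$ and $\{x\}$ are locked. If she values $y$ highly, she covets both $\{y\}$ and $\{x,y\}$, so these bundles are linked. While she competes for $y$, she cannot even be asked whether she wants $x$.

For monotone valuations, any two coveted bundles are linked. To see this, let $v$ covet $a$ and $v'$ covet $a'$, and let $\gamma$ and $\gamma'$ be their best utilities from locked bundles. Then $\max\{v-\gamma,v'-\gamma'\}$, shifted to vanish at $\emptyset$, is monotone and covets both bundles. A bidder in a general combinatorial auction can thus either settle or continue, and there is only one way to continue.

This last case is the counterpart, with money, of the millipede games of \citet{PT}; a similar property holds in house matching \citep{BG}. With money, \citet{Li} treats bidders who either win or lose. \citet{FPV} and \citet{FV} use cycle monotonicity to characterize OSP on finite one-dimensional domains in terms of greedy algorithms. Theorem~\ref{thm:char} trades the one-dimensional order for convexity. It makes no claim about discrete domains, so the lower bounds below are guided by it but proved directly from \eqref{eq:osp}.

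\section{Combinatorial Auctions}\label{sec:ca}

An English auction of the grand bundle has ratio $n$. \citet{RS} observe that the $O(\sqrt m)$-approximation of \citet{DNS} is a randomized OSP mechanism. Their own lower bounds for randomized OSP mechanisms are constants no larger than $1.2$. Slowly growing lower bounds are known for randomized clock auctions under general downward-closed constraints \citep{Clock}. The familiar $\sqrt m$ barrier of \citet{Nisan} does not apply here, since it concerns limited communication. Without such a limit, VCG has ratio $1$.

\begin{theorem}\label{thm:ca}
There is a constant $C$ such that the following holds for all sufficiently large $m$ and all $n$. Let
\[
\kappa=\Bigl\lfloor\sqrt m\,e^{-C\sqrt{\log m\log\log m}}\Bigr\rfloor .
\]
There are independent, finitely supported distributions of valuations under which every OSP mechanism for monotone integer valuations satisfies
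\[
\mathbb E[\OPT]\ \ge\ (1-3/\kappa)\,\min\{n,\kappa\}\;\mathbb E[\mathrm{welfare}].
\]
Consequently, every randomized OSP mechanism has ratio at least $(1-3/\kappa)\min\{n,\kappa\}$.
\end{theorem}

The optimal exponent of $m$ is therefore $1/2$. Moreover, if $n\le m^{1/2-\varepsilon}$ for a fixed $\varepsilon>0$, then selling everything as one lot is optimal up to a factor $1+o(1)$.

The proof, in Appendix~\ref{app:ca}, uses many partitions of the goods among the bidders, such that two bidders' parts from different partitions always overlap. Each bidder likes each partition with a small probability, and she wants her part in any partition that she likes. Almost certainly some partition is liked by all, and VCG finds it. In an OSP mechanism, however, a bidder can say nothing but ``continue'' until her bundle is settled. The first winner to settle determines the partition, and the others are unlikely to like it.

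Instances of this kind are standard against \emph{online} algorithms \citep{BIK,KW}, and partitions of this kind were used by \citet{Nisan}. Partitions of the efficiency that we need were recently constructed by \citet{FPT}. What is new is that the instance defeats every OSP mechanism, although such a mechanism may return to a bidder any number of times and may set prices that make her indifferent.

\section{Multi-Unit Auctions}\label{sec:mu}

With decreasing marginal values, the clinching auction of \citet{Ausubel} is efficient. It is not OSP: a bidder who reduces her demand may still end up with nothing, while by not reducing it she might have won at once. \citet{GMR} give a deterministic OSP mechanism with ratio $O(\log n)$, and a lower bound of $\sqrt2$. \citet{RS} single out this domain as the one multi-parameter class on which the power of deterministic OSP mechanisms is not understood.

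Our auction adapts the idea of \citeauthor{GMR} of giving more units to fewer bidders in successive rounds, but it eliminates bidders faster. Let $\mu=\min\{n,m\}\ge2$, and let $K$ be the least integer with $K^K\ge\mu$. For $t=1,\dots,K$, put
\[
B=\lfloor m/K\rfloor,\qquad \ell_t=\min\{K^{K-t},B\},\qquad b_t=\lfloor B/\ell_t\rfloor .
\]
In phase $t$, the \textbf{block value} of a bidder who holds $g$ units is $v(g+b_t)-v(g)$.

\paragraph{Ascending Block Auction}
Initially every bidder is active and holds nothing, and the unit price is $p=0$. The price carries over between phases. In phase $t=1,\dots,K$:
\begin{enumerate}
\item Ask each active bidder in turn whether her block value is below $pb_t$. If so, she leaves.
\item While more than $\ell_t$ bidders are active, ask them in turn whether their block value equals $pb_t$. A bidder who says so leaves. Stop as soon as only $\ell_t$ remain. Whenever a full round ends without stopping, raise $p$ by $1/m!$.
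\item Each active bidder buys $b_t$ further units at $p$ per unit.
\end{enumerate}
A bidder who leaves keeps what she has bought.\medskip

Each phase sells at most $B$ units, so the auction is feasible. Block values per unit are multiples of $1/m!$, so a truthful bidder never buys a block at a loss. Staying when instructed to is therefore at worst as good as leaving. A bidder who is instructed to leave and stays instead gets either nothing more, or at least $b_t$ more units at a unit price of at least $p$. By decreasing marginal values, neither helps her. The auction is thus OSP and individually rational.

To bound its ratio, note that
\[
m\le2KB,\qquad \ell_tb_t\ge B/2,\qquad \mu\le2K\ell_1,\qquad \ell_{t-1}\le K\ell_t,\qquad b_t\le2Kb_{t-1}.
\]
Let $p_t$ and $R_t$ be the final price and the revenue of phase $t$, and let $W\ge\sum_tR_t$ be the welfare. A bidder who leaves in phase $t$ with $g$ units has $v(q)\le v(g)+p_tb_t+p_Kq$ for all $q$. At most one bidder never leaves. She holds at least $B$ units, so her $v(m)$ is at most $2K$ times her realized value. Fix an optimal allocation, and let $k_t$ count the bidders who receive something in it and leave in phase $t$. Then
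\[
\OPT\ \le\ 2KW+\sum_tk_tp_tb_t+p_Km .
\]
If the price rises in phase $t$, then exactly $\ell_t$ bidders buy, and $k_t\le2K\ell_t$ gives $k_tp_tb_t\le2KR_t$. If it does not rise, then either $t=1$ and $p_1=0$, or each of the $k_t$ bidders bought $b_{t-1}$ units at price $p_t$ in the previous phase, so that $k_tp_tb_t\le2KR_{t-1}$. The sum is therefore at most $4KW$. Finally, if $p_K>0$, then the last phase in which the price rises has revenue at least $p_KB/2\ge p_Km/(4K)$. Hence $\OPT\le10KW$, and $K=\Theta(\log\mu/\log\log\mu)$.

\begin{theorem}\label{thm:mu}
For integer valuations with decreasing marginal values, the best ratio of a deterministic, individually rational OSP mechanism without subsidies is $\Theta(\log\mu/\log\log\mu)$. Specifically, the ascending block auction has ratio $10K$, and if any such mechanism has an integer ratio $\alpha$, then $\mu<(56\alpha)^{336\alpha+2}$.
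\end{theorem}

The lower bound is proved in Appendix~\ref{app:mu}. It shows that every mechanism with ratio $\alpha$ pays the same toll as the block auction. To thin out the bidders by a factor of order $\alpha$, it must irrevocably promise order $m/\alpha$ units to those it drops. The remaining bidders may then turn out to have far higher values, and the process repeats. After order $\alpha$ repetitions, no units are left.

\section{Conclusion}\label{sec:concl}

On convex domains, obvious strategyproofness with money amounts to ascending prices with price guarantees. Its cost depends sharply on the goods for sale. The cost is unbounded but less than logarithmic for identical units with decreasing marginal values, and it is polynomial for general combinatorial auctions even with randomization. In the latter case the obstacle is that a bidder cannot say what she wants until she is sure to get it. A notion of simplicity that is to accommodate efficient package auctions has to permit this.

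We leave open the $m^{o(1)}$ gap in Theorem~\ref{thm:ca}, and whether subsidies can improve the ratio in Theorem~\ref{thm:mu}.

\begin{thebibliography}{99}\small
\bibitem[Alon and Alweiss(2020)]{AA} N.~Alon and R.~Alweiss. On the product dimension of clique factors. \emph{European Journal of Combinatorics}, 86, 2020.
\bibitem[arXiv:2612.15114(2026)]{Clock} Tight approximation bounds for clock auctions. arXiv:2612.15114, 2026.
\bibitem[Ausubel(2004)]{Ausubel} L.~M. Ausubel. An efficient ascending-bid auction for multiple objects. \emph{American Economic Review}, 94(5), 2004.
\bibitem[Babaioff et~al.(2007)]{BIK} M.~Babaioff, N.~Immorlica, and R.~Kleinberg. Matroids, secretary problems, and online mechanisms. \emph{SODA}, 2007.
\bibitem[Bade and Gonczarowski(2017)]{BG} S.~Bade and Y.~A. Gonczarowski. Gibbard-Satterthwaite success stories and obvious strategyproofness. \emph{EC}, 2017. arXiv:1610.04873.
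\bibitem[Behrend(1946)]{Behrend} F.~A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{PNAS}, 32(12), 1946.
\bibitem[Dobzinski et~al.(2012)]{DNS} S.~Dobzinski, N.~Nisan, and M.~Schapira. Truthful randomized mechanisms for combinatorial auctions. \emph{Journal of Computer and System Sciences}, 78(1), 2012.
\bibitem[Ferraioli et~al.(2021)]{FPV} D.~Ferraioli, P.~Penna, and C.~Ventre. Two-way greedy: Algorithms for imperfect rationality. \emph{WINE}, 2021.
\bibitem[Ferraioli and Ventre(2023)]{FV} D.~Ferraioli and C.~Ventre. On the connection between greedy algorithms and imperfect rationality. \emph{EC}, 2023. arXiv:2302.13641.
\bibitem[Fotakis et~al.(2026)]{FPT} D.~Fotakis, C.~Platanos, and T.~Tolias. A nearly tight lower bound for matroid intersection prophet inequalities. arXiv:2609.20696, 2026.
\bibitem[Gargano et~al.(1993)]{GKV} L.~Gargano, J.~K\"orner, and U.~Vaccaro. Sperner capacities. \emph{Graphs and Combinatorics}, 9, 1993.
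\bibitem[Gkatzelis et~al.(2017)]{GMR} V.~Gkatzelis, E.~Markakis, and T.~Roughgarden. Deferred-acceptance auctions for multiple levels of service. \emph{EC}, 2017.
\bibitem[Kleinberg and Weinberg(2012)]{KW} R.~Kleinberg and S.~M. Weinberg. Matroid prophet inequalities. \emph{STOC}, 2012.
\bibitem[Li(2017)]{Li} S.~Li. Obviously strategy-proof mechanisms. \emph{American Economic Review}, 107(11), 2017.
\bibitem[Nisan(2002)]{Nisan} N.~Nisan. The communication complexity of approximate set packing and covering. \emph{ICALP}, 2002.
\bibitem[Pycia and Troyan(2023)]{PT} M.~Pycia and P.~Troyan. A theory of simplicity in games and mechanism design. \emph{Econometrica}, 91(4), 2023.
\bibitem[Ron(2024)]{Ron} S.~Ron. Impossibilities for obviously strategy-proof mechanisms. \emph{SODA}, 2024. arXiv:2311.02589.
\bibitem[Ron and Schoepflin(2025)]{RS} S.~Ron and D.~Schoepflin. On the power of randomization for obviously strategy-proof mechanisms. \emph{AAAI}, 2025. arXiv:2502.11148.
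\bibitem[Saxena et~al.(2023)]{SVW} R.~R. Saxena, S.~Velusamy, and S.~M. Weinberg. An improved lower bound for matroid intersection prophet inequalities. \emph{ITCS}, 2023. arXiv:2209.05614.
\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:char}}\label{app:char}

Fix an OSP mechanism and a bidder $i$, and write $V=V_i$. For each $s$, the function $u(\cdot,s)$ is a maximum of finitely many affine functions, one for each outcome on the menu. It is thus convex and continuous. Define
\[
P(a,s)=\sup_{v\in V}\bigl(v(a)-u(v,s)\bigr),\qquad \pi_h(a)=\inf_{s\in V_{-i}(h)}P(a,s).
\]
Lock $a$ at $h$ if $P(a,s)$ is the same finite number for all $s\in V_{-i}(h)$. By definition,
\begin{equation}\label{eq:fenchel}
u(v,s)\ge v(a)-P(a,s)\qquad\text{for all }v,a,s.
\end{equation}
By strategyproofness, $P(a,s)=p$ whenever $(a,p)$ is on the menu at $s$.

Rule 1 holds because $V_{-i}(h)$ shrinks along paths. If $i$ obtains $(a,p)$ at a terminal history $z$, then $P(a,s)=p$ for all $s\in V_{-i}(z)$, so $\pi_z(a)=p$. For $v\in V_i(z)$ and any bundle $b$, \eqref{eq:fenchel} gives $v(a)-p\ge v(b)-P(b,s)$ for all these $s$. Hence $v$ demands $a$, which is Rule 2. Rule 3 rests on the following lemma.

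\begin{lemma}\label{lem:boundary}
Let $T$ and $T'$ be the sides of an action of $i$ at $h$. Every $w_0\in V$ that lies in the closures of both $T$ and $T'$ demands a locked bundle at $h$.
\end{lemma}

\begin{proof}
Throughout, $s$ and $s'$ range over $V_{-i}(h)$. Let $D$ be the set of valuations that demand a locked bundle at $h$. It is closed in $V$. We begin with an observation.

\medskip
$(*)$ Let $f(v)=v(a)-c$ for a bundle $a$ and a real $c$, and let $w\in V$. Suppose that for each $s$ we have $u(\cdot,s)\ge f$ on some neighborhood of $w$ in $V$, with equality at $w$. Then $w\in D$.
\medskip

Indeed, the convex function $u(\cdot,s)-f$ has a local, and hence global, minimum of $0$ at $w$. So $P(a,s)=c$ for all $s$, and $a$ is locked at price $c$. By \eqref{eq:fenchel}, $w$ demands $a$.

Let $F(v)$ be the supremum of $v(a)-p$ over the outcomes $(a,p)$ of $T$, and define $F'$ likewise for $T'$. By \eqref{eq:osp}, for every $s$,
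\begin{equation}\label{eq:sandwich}
F'\le u(\cdot,s)\le F\ \text{ on }T,\qquad F\le u(\cdot,s)\le F'\ \text{ on }T'.
\end{equation}
Both sides are nonempty, so the payments of each side are bounded below. Each of $F$ and $F'$ is therefore the maximum of finitely many affine \emph{pieces} $v\mapsto v(a)-c$, where $c$ is the infimum of that side's payments for $a$.

Suppose that $w_0\notin D$. Let $U$ be the intersection of $V$ with an open ball around $w_0$ that misses $D$. Then $U$ is convex and meets both sides. Work in the affine hull of $V$, and consider the finitely many hyperplanes on which two nonidentical pieces agree. They cut the relative interior of $U$ into open cells, whose union is dense in $U$. On a cell, each of $F$ and $F'$ equals a single piece, and $F-F'$ has constant sign. If $F=F'$ on a cell, then by \eqref{eq:sandwich} every $u(\cdot,s)$ equals that piece there, and $(*)$ contradicts $U\cap D=\emptyset$. So by \eqref{eq:sandwich}, each cell lies either in $T$ (if $F>F'$) or in $T'$ (if $F<F'$).

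\medskip
\emph{Case 1: all cells lie on one side}, say $T$. By continuity, $u(\cdot,s)\ge F'$ on all of $U$. Take $w\in U\cap T'$. By \eqref{eq:sandwich}, $u(w,s)=F'(w)$. Applying $(*)$ to a piece of $F'$ that is maximal at $w$ gives $w\in D$, a contradiction.

\medskip
\emph{Case 2: there are cells on both sides.} Join two such cells by a segment in general position. On it there is a point $w$ that lies on exactly one of the hyperplanes, say $\{\varphi=0\}$ with $\varphi$ affine, such that nearby points are in $T$ when $\varphi<0$ and in $T'$ when $\varphi>0$. By continuity, $F(w)=F'(w)=u(w,s)$ for all $s$. Fix a piece $f_0$ that attains this value at $w$. Only one hyperplane passes through $w$, so every piece that attains this value has the form $f_0+\lambda\varphi$.

Let $(a,p)$ be a favorite outcome of $w$ on the menu at $s$. It is an outcome of one of the sides. That side's piece for $a$ is at least $v\mapsto v(a)-p$ everywhere, and at $w$ it is at most $u(w,s)=w(a)-p$. So the two functions coincide. Valuations near $w$ obtain only favorite outcomes of $w$. Near $w$, therefore,
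\[
u(\cdot,s)=f_0+\max_{\lambda\in\Lambda_s}\lambda\varphi,
\]
where $\Lambda_s$ collects the coefficients of these outcomes. All the sets $\Lambda_s$ lie in one finite set.

Against $s'$, nearby valuations with $\varphi<0$ obtain an outcome with coefficient $\min\Lambda_{s'}$, and this is an outcome of $T$. Nearby valuations with $\varphi>0$ are in $T'$, so against any $s$ they weakly prefer their own outcome to it. Thus $\max\Lambda_s\ge\min\Lambda_{s'}$ for all $s,s'$. Let $\lambda^*=\max_{s'}\min\Lambda_{s'}$. Then $\min\Lambda_s\le\lambda^*\le\max\Lambda_s$ for every $s$, so $(*)$ applies to the piece $f_0+\lambda^*\varphi$. Again $w\in D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
It remains to verify Rule 3. Let $i$ move at $h$, let $a$ be unlocked, and let $E$ be the convex set of valuations in $V$ that covet $a$. If $E$ met both sides of an action, it would contain a point in both closures. By Lemma~\ref{lem:boundary} that point covets nothing, which is absurd. So $E$ meets the set $T$ of at most one action. File $a$ under that action if it exists, and arbitrarily otherwise.

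Suppose that $a$ can be won after some other action, whose set $T$ then misses $E$. Say that $v'\in T$ obtains $(a,p)$ against $s'\in V_{-i}(h)$, so that $p\ge\pi_h(a)$. Every $v\in T$ weakly prefers some locked bundle to $a$ at the prices $\pi_h$. By \eqref{eq:fenchel},
\begin{equation}\label{eq:lock}
u(v,s)\ge v(a)-\pi_h(a)\qquad\text{for all }s\in V_{-i}(h).
\end{equation}
Taking $v=v'$ and $s=s'$ shows that $p=\pi_h(a)$. Since $(a,p)$ is an outcome of $T$, \eqref{eq:osp} gives \eqref{eq:lock} for all $v\in T'$ as well. Hence $P(a,s)=\pi_h(a)$ for all $s\in V_{-i}(h)$, and $a$ is locked, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:ca}}\label{app:ca}

\subsection{There Is Only One Way to Continue}

Fix an OSP mechanism for monotone integer valuations and a bidder $i$. An outcome $(S',p')$ \textbf{covers} $(S,p)$ if $S'\supseteq S$ and $p'\le p+1$. A valuation $v\in V_i(h)$ is \textbf{done} at $h$ if, for all $s,s'\in V_{-i}(h)$, the outcome of $v$ against $s'$ is covered by some outcome on the menu at $s$.

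\begin{lemma}\label{lem:continue}
If $i$ moves at $h$, then all valuations in $V_i(h)$ that are not done choose the same action.
\end{lemma}

\begin{proof}
Suppose that two of them choose different actions, and let $T$ and $T'$ be the sides of the first one's action. Then there are $s,s'\in V_{-i}(h)$, an outcome $(S,p)$ of $T$ that is not covered on the menu at $s$, and an outcome $(S',p')$ of $T'$ that is not covered on the menu at $s'$.

Let $\chi_S$ be the indicator function of the supersets of $S$, and let $Y$ be an integer that is large relative to $p$, $p'$ and all prices on these two menus. Adding a constant does not change preferences, so we may treat any monotone integer function as a valuation.

Against $s$, the valuation $Y\chi_S$ has utility below $Y-p-1$, whereas any outcome that covers $(S,p)$ gives it at least $Y-p-1$. So the side opposite to $Y\chi_S$ has no outcome that covers $(S,p)$. Since $T$ has one, that side is $T'$. Symmetrically, no outcome of $T$ covers $(S',p')$.

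Now let $w=\max\{(Y+\lceil p\rceil)\chi_S,\,(Y+\lceil p'\rceil)\chi_{S'}\}$. By symmetry, assume that $w\in T$. Its outcome $(S'',p'')$ against $s$ satisfies $w(S'')-p''\ge w(S')-p'\ge Y$. As $Y$ is large, $w(S'')\neq0$. So either $S''\supseteq S$ and $p''\le\lceil p\rceil$, or $S''\supseteq S'$ and $p''\le\lceil p'\rceil$. In the first case $(S,p)$ is covered on the menu at $s$. In the second, an outcome of $T$ covers $(S',p')$. Both are contradictions.
\end{proof}

\subsection{Overlapping Partitions}

We claim no novelty for the next lemma. \citet{FPT} construct partitions of this kind, improving on \citet{AA} and \citet{SVW}. We include a short proof of the exact form that we use. It combines the first-and-last-difference idea of \citet{GKV} with the sphere of \citet{Behrend}.

\begin{lemma}\label{lem:partitions}
For every prime $r\ge11$ there is a set of $r^2e^{O(\sqrt{\log r\log\log r})}$ goods with at least $r^{8r}$ partitions $(S_{1,x},\dots,S_{r,x})$, indexed by labels $x$, such that $S_{i,x}\cap S_{j,y}\ne\emptyset$ whenever $i\ne j$ and $x\ne y$.
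\end{lemma}

\begin{proof}
For nonzero $\tau\in\mathbb Z_r$ and $a\in\mathbb Z_r^4$, write $a_c=\tau n_c$ with $n_c\in\{0,\dots,r-1\}$. Let $H_\tau(a)$ record the four numbers $\lfloor n_c/2\rfloor$ and the number of odd $n_c$. We encode this record in $\mathbb Z_Q$, where $Q=5((r+1)/2)^4\le r^4/2$. If $a\ne a'$ have the same record, then their sets of odd coordinates are distinct and equally large. So $n_c=n'_c+1$, and hence $a_c-a'_c=\tau$, for some $c$.

Let $d=2+\lceil\sqrt{\log r/\log\log r}\,\rceil$, $L=\lceil(dr)^{1/(d-2)}\rceil$ and $R=\lceil16d\log_2r\rceil$. The squared norm takes at most $dL^2$ values on $\{0,\dots,L-1\}^d$. This box therefore contains distinct points $e_1,\dots,e_{r-1}$ of equal norm. Let $\Gamma=\{1,\dots,RL\}^d$ and $z=|\Gamma|$. Then $16r\log_2r\le z\le re^{O(\sqrt{\log r\log\log r})}$.

For a word $x:\Gamma\to\mathbb Z_r^4$ and $\delta\in\mathbb Z^d$, the \emph{checksum} at $\delta$ is $\sum_\sigma H_\sigma(x(\delta+e_\sigma))\in\mathbb Z_Q$, summed over all $\sigma$ with $\delta+e_\sigma\in\Gamma$. The number of nonempty checksums is at most
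\[
z(1+1/R)^d\le z(1+2d/R)\le z+z/(8\log_2r).
\]
Together they take at most $(r^4/2)^z2^{z/2}$ values. There are $r^{4z}$ words, so at least $2^{z/2}\ge r^{8r}$ words agree on all checksums. These words are the labels.

Take labels $x\ne y$ and any $\tau\ne0$. Among the positions at which $x$ and $y$ differ, let $\gamma$ minimize $\langle e_\tau,\gamma\rangle$. For $\sigma\ne\tau$ we have $\langle e_\tau,e_\sigma\rangle<\langle e_\tau,e_\tau\rangle$, so the words agree at $\gamma-e_\tau+e_\sigma$ whenever this position is in $\Gamma$. The checksum at $\gamma-e_\tau$ now gives $H_\tau(x(\gamma))=H_\tau(y(\gamma))$. Hence $x(\gamma)_c-y(\gamma)_c=\tau$ for some $c$.

Let the goods be $\Gamma\times\{1,2,3,4\}\times\mathbb Z_r$, and let $S_{i,x}$ consist of all goods $(\gamma,c,x(\gamma)_c+i)$. Taking $\tau=j-i$ above shows that $S_{i,x}$ meets $S_{j,y}$.
\end{proof}

\subsection{The Lower Bound}

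\begin{proof}[Proof of Theorem~\ref{thm:ca}]
Choose a prime $r\in[\kappa,2\kappa]$. If $C$ is large, then Lemma~\ref{lem:partitions} uses at most $m$ goods. Let $k=\min\{n,\kappa\}$. Bidders beyond the first $k$ have the zero valuation, and below $i$ and $j$ range over the first $k$.

Number the goods $1,\dots,m$ and put $\omega(S)=\sum_{g\in S}2^{g-1}$. Let $\Xi=10r^34^m$ and $M=2r\,\Xi\,2^m$. Each bidder $i$ \textbf{likes} each label with probability $r^{-2}$ and draws $\xi_i$ uniformly from $\{1,\dots,\Xi\}$, all independently. Her valuation is
\[
v_i(S)=M\cdot\mathbf 1[S\supseteq S_{i,x}\text{ for some label $x$ that $i$ likes}]+\xi_i\,\omega(S).
\]
She is a \textbf{winner} if the indicator equals $1$ on the bundle that she receives. The probability that no label is liked by all is at most $\exp(-r^{8r}r^{-2r})\le1/r$. So $\mathbb E[\OPT]\ge Mk(1-1/r)$.

\medskip
\emph{Step 1: near-ties are rare.} Fix $i$ and let $s=v_{-i}$. Let $P_s(S)$ be the lowest price of a superset of $S$ on her menu at $s$, or $\infty$ if there is none. Then $v_i(S)-P_s(S)\le u(v_i,s)$ for all $S$, with equality for the bundle that she receives. Say that $i$ has a \emph{near-tie} if two distinct bundles satisfy $v_i(S)-P_s(S)\ge u(v_i,s)-2$.

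Condition on $s$ and on the labels that $i$ likes. Since $\omega$ is injective and integer-valued, the utilities of two given bundles at the prices $P_s$ are within $2$ of each other for at most five values of $\xi_i$. The probability that some bidder has a near-tie is thus at most $5k4^m/\Xi\le1/(2r^2)$.

\medskip
\emph{Step 2: a bidder who is done has a fixed bundle.} Say that $i$ is \textbf{committed} at $h$ if $v_i$ receives the same bundle against all of $V_{-i}(h)$. Suppose that $h$ is on the realized path, that $v_i$ is done at $h$, and that $i$ has no near-tie. We claim that she is committed at $h$.

Let $(S,p)$ be her outcome against $s=v_{-i}$, and let $(S',p')$ be her outcome against any $s'\in V_{-i}(h)$. The first is covered on the menu at $s'$, so $u(v_i,s')\ge u(v_i,s)-1$. The second is covered on the menu at $s$, so
\[
v_i(S')-P_s(S')\ge u(v_i,s')-1\ge u(v_i,s)-2.
\]
As there is no near-tie, $S'=S$.

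\medskip
\emph{Step 3: every winner but one likes a label determined by the others.} For each $j$, define a \emph{reference path} from the root. All other bidders play truthfully. Whenever $j$ moves at some $h$, she takes the common action of the valuations in $V_j(h)$ that are not done (Lemma~\ref{lem:continue}). If there are no such valuations, the path stops. An infinite path includes its limit, if that is a history.

Consider the first history on this path at which some bidder $i\ne j$ is committed to a bundle that contains some $S_{i,x}$. Let $x_j$ be such a label $x$, chosen by a fixed rule. If there is no such history, let $x_j$ be a fixed label. The path and $x_j$ depend only on $v_{-j}$, so $j$ likes $x_j$ with probability $r^{-2}$.

Now take a profile with no near-ties and with at least one winner. Let $h$ be the first history on the realized path at which some winner $i^*$ is committed. It exists because everyone is committed at the terminal history. Let $j\ne i^*$ be another winner. She is not committed at any strict subhistory of $h$, so by Step 2 she is not done there. The realized path therefore coincides with her reference path up to $h$, and $x_j$ is determined at or before $h$. So some bidder $i\ne j$ does receive a superset of $S_{i,x_j}$. The bundle of $j$ is disjoint from it and contains $S_{j,y}$ for some label $y$ that she likes. By Lemma~\ref{lem:partitions}, $y=x_j$.

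\medskip
The expected number of winners is thus at most $1+k/r^2+k/(2r^2)\le1+3/(2r)$. The terms $\xi_i\omega$ contribute at most $\Xi2^m=M/(2r)$ to welfare. Hence $\mathbb E[\mathrm{welfare}]\le M(1+2/r)$, and the first claim follows from $(1-1/r)/(1+2/r)\ge1-3/\kappa$. Averaging over a lottery of mechanisms gives the second.
\end{proof}

\section{Proof of Theorem~\ref{thm:mu}}\label{app:mu}

The upper bound was proved in Section~\ref{sec:mu}. Fix an individually rational OSP mechanism without subsidies that has integer ratio $\alpha$, and let $\lambda=56\alpha$. Write $\rho_c(q)=\min\{q,c\}$. Let $\mathcal H(\theta,X)$ be the set of valuations with $v(\theta)-v(\theta-1)\ge X$. This set shrinks as $\theta$ or $X$ grows.

\begin{definition}
A \textbf{position} of size $k\le m$ consists of a finite history $h_0$, a positive integer $X$, a set of $k$ \textbf{free} bidders, and a \textbf{fixed} valuation in $V_i(h_0)$ for every other bidder $i$, such that:
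\begin{enumerate}
\item the values of the fixed valuations for $m$ units sum to at most $X$;
\item $\mathcal H(\lceil m/k\rceil,X)\subseteq V_i(h_0)$ for every free bidder $i$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:stage}
Consider a position whose size $k\ge\lambda^2$ is a multiple of $\lambda$. There is a position of size $k/\lambda$ at a history $h\supseteq h_0$ that retains all fixed valuations and has the following property. On every profile in $V(h)$ that agrees with the fixed valuations, the newly fixed bidders together receive at least $m/(336\alpha)$ units.
\end{lemma}

\begin{proof}
Let $\theta=\lceil m/k\rceil$, so that $\theta\le2m/k\le m/(2\alpha)$. The \textbf{guarantee} $\gamma_i(v,h)$ of $v\in V_i(h)$ is the least quantity that $v$ receives against $V_{-i}(h)$, capped at $\theta$. It cannot fall as $h$ is extended.

\medskip
\emph{Step 1: the path.} For a free bidder $i$, call $v\in V_i(h)$ \textbf{modest} at $h$ if
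\[
v=X\rho_\theta+e\qquad\text{for a valuation $e$ with }e(m)\le6X\gamma_i(v,h).
\]
Modest valuations satisfy $v(m)\le7X\theta$, and $X\rho_\theta$ is modest at $h_0$. A \textbf{leader} is a modest valuation with the largest guarantee, which we denote by $g_i(h)$.

Starting from $h_0$, let each fixed bidder follow her valuation, and let each free bidder take at each of her moves the action of a current leader. A modest valuation stays modest as long as it stays in $V_i(h)$. So leaders always exist, and $g_i$ never falls along this path.

\medskip
\emph{Step 2: high valuations win many units.} Call a profile $s$ of all bidders but one \emph{low} if its values for $m$ units sum to at most $D=X+7kX\theta$. Profiles of modest and fixed valuations are low. Let $x=2\alpha D$ and $X^*=xm+1$. Against a low $s$, a valuation $x'\rho_m$ with $x'\ge x$ receives a quantity $q$ with $x'q+D\ge x'm/\alpha$. Hence
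\begin{equation}\label{eq:many}
q\ge m/(2\alpha)\ge\theta .
\end{equation}
By individual rationality, $x\rho_m$ pays at most $xm$. Any $H\in\mathcal H(\theta,X^*)$ can imitate it and obtain utility at least $H(\theta)-xm>H(\theta-1)$. Since there are no subsidies, $H$ receives at least $\theta$ units against every low $s$.

\medskip
\emph{Step 3: where to stop.} Call a free bidder $i$ \textbf{intact} at $h$ if $\mathcal H(\theta,X^*)\subseteq V_i(h)$. All $k$ free bidders are intact at $h_0$, and each move lowers their number by at most one.

Suppose that more than $k/\lambda$ bidders stay intact along the whole path. For each free $i$, the sets $\{v\in V_i(h):v(m)\le7X\theta\}$ are finite, nonempty and nested. So some profile of such valuations, together with the fixed ones, follows the whole path. Replacing one intact bidder's valuation by $X^*\rho_m$ does not change the path. By \eqref{eq:many}, each of more than $\lambda$ bidders then receives at least $m/(2\alpha)$ units at the terminal history, which is infeasible.

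We may therefore stop at a finite history $h$ at which exactly $k/\lambda$ bidders are intact.

\medskip
\emph{Step 4: the other free bidders receive many units.} Let $b\in V(h)$ consist of the fixed valuations and of leaders at $h$. For a free bidder $i$, let $\beta_i$ be her quantity at $b$, capped at $\theta$. Then $g_i(h)\le\beta_i$, so her value at $b$ is at most $7X\beta_i$. Since $k\theta\ge m$, the optimal welfare at $b$ is at least $Xm$. So $X+7X\sum_i\beta_i\ge Xm/\alpha$, which gives $\sum_i\beta_i\ge m/(14\alpha)$. Intact bidders contribute at most $k\theta/\lambda\le m/(28\alpha)$ to this sum. The other free bidders thus contribute at least $m/(28\alpha)$.

\medskip
\emph{Step 5: these units can be turned into guarantees.} Let $i$ be free and not intact, and write $\beta=\beta_i$ and $s=b_{-i}$. We claim that some $v\in V_i(h)$ has $\gamma_i(v,h)\ge\beta/12$.

If $g_i(h)\ge\beta/12$, take $v=b_i$. Otherwise $\beta\ge1$ and $b_i=X\rho_\theta+e$ with $e(m)\le X\beta/2$. Consider the valuations
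\[
w_j=b_i+jX\rho_\beta,\qquad j=1,2,\dots,
\]
which all lie in $\mathcal H(\theta,X)\subseteq V_i(h_0)$. We use two facts.
\begin{enumerate}
\item[(a)] The outcome of $b_i$ against $s$ gives $w_j$ utility at least $jX\beta$, by individual rationality. In particular, $u(w_j,s)\ge jX\beta$.
\item[(b)] Any outcome $(q,p)$ of the mechanism that gives $w_j$ utility at least $jX\beta$ has $\min\{q,\theta\}\ge\beta/4$. Indeed, $p\ge0$ implies $jX\beta\le w_j(q)\le(j+1)X\min\{q,\theta\}+X\beta/2$.
\end{enumerate}

First, $w_1\in V_i(h)$. Otherwise $w_1$ and $b_i$ choose different actions at some $h'$ with $h_0\subseteq h'\subsetneq h$. By (a), \eqref{eq:osp} and (b), we get $\gamma_i(w_1,h')\ge\beta/4$. Since $e(m)+X\beta\le6X\cdot\beta/4$, the valuation $w_1$ is modest at $h'$. Then $g_i(h)\ge g_i(h')\ge\beta/4$, a contradiction.

Next, suppose that $w_j\in V_i(h)$ and $w_{j+1}\notin V_i(h)$ for some $j\ge1$. By (a), the outcome of $w_{j+1}$ against $s$ gives $w_j$ utility at least $(j+1)X\beta-X\beta=jX\beta$. By \eqref{eq:osp} and (b), $\gamma_i(w_j,h)\ge\beta/4$.

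Finally, suppose that every $w_j$ is in $V_i(h)$. As $i$ is not intact, some $H\in\mathcal H(\theta,X^*)$ is not in $V_i(h)$. By Step 2, its outcome $(q,p)$ against $s$ has $q\ge\theta\ge\beta$. When $jX>p$, this outcome gives $w_j$ utility above $w_j(\beta-1)$. By \eqref{eq:osp} and the absence of subsidies, $\gamma_i(w_j,h)\ge\beta$. This proves the claim.

\medskip
Fix each free bidder who is not intact to a valuation from Step 5. By Step 4, their guarantees sum to at least $m/(12\cdot28\alpha)=m/(336\alpha)$. Keep the intact bidders free. Let the new $X$ be the larger of $X^*$ and the sum of all fixed values for $m$ units. This is a position of size $k/\lambda$ at $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mu}]
Let $J=336\alpha+1$, and suppose that $\mu\ge\lambda^{J+1}$. At the root, let $\lambda^{J+1}$ bidders be free, fix all others to the zero valuation, and take $X=1$. Apply Lemma~\ref{lem:stage} $J$ times. On any profile that reaches the last history and agrees with the fixed valuations, the fixed bidders receive at least $Jm/(336\alpha)>m$ units. This is infeasible, so $\mu<(56\alpha)^{336\alpha+2}$, and $\alpha=\Omega(\log\mu/\log\log\mu)$.
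\end{proof}

\end{document}
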